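\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts,mathtools}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\labelenumi}{{\rm (\roman{enumi})}}
\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\Br{{\rm Br}}
\def\Tw{{\rm Tw}}
\def\Hom{{\rm Hom}}
\def\Supp{{\rm Supp}\,}
\def\pt{[{\rm pt}]}
\def\ex#1{\langle #1 \rangle_{\rm ex}}

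\begin{document}
\title[Exceptional collections on anticanonical surfaces]{Simple tilts and full exceptional collections on anticanonical rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bondal--Polishchuk conjectured that any two full exceptional collections are related by mutations and shifts.
We prove the conjecture for every rational surface with an integral anticanonical curve.
This covers all rational elliptic surfaces with a section, and the blow-ups of the plane at any number of smooth points of an integral cubic.
The main step turns an exceptional object supported on a curve into a sheaf by simple tilts, for an arbitrary configuration of $(-2)$-curves.
\end{abstract}
\maketitle

\section{Introduction}
Mutations and shifts define an action of the group $\Br_n \ltimes \ZZ^n$ on exceptional collections of length $n$ in a triangulated category.
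Bondal--Polishchuk conjectured that the action on full exceptional collections is transitive \cite[Conjecture 2.2]{BP}.
The conjecture fails for certain Fukaya categories \cite{CHS}, and Nordskova recently found a counterexample among smooth projective threefolds \cite{N}.
It holds for Fano threefolds of Picard number one \cite{NV}.

For surfaces the problem is open.
Kuleshov--Orlov proved transitivity for del Pezzo surfaces \cite{KO}.
Ishii--Okawa--Uehara proved it for the Hirzebruch surface $\FF_2$ and conjectured it for weak del Pezzo surfaces \cite[Conjecture 1.3 (4)]{IOU}.
Krah treated collections of line bundles on the blow-up of $\PP^2$ at nine very general points \cite{K1}.

We consider smooth projective complex surfaces $X$ with the following property:
\begin{itemize}
\item[(A)] $X$ is rational, and $|-K_X|$ contains an integral curve.
\end{itemize}
Apart from $\FF_0$ and $\FF_2$, these are the blow-ups of $\PP^2$ at finitely many, possibly infinitely near, smooth points of an integral cubic.
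Those with $K_X^2 > 0$ are the weak del Pezzo surfaces.
Our main interest is the range $K_X^2 \le 0$, where the Picard number is unbounded and the $(-2)$-curves can form configurations of affine or indefinite type.
Spherical twists along these curves produce exceptional objects with arbitrarily many cohomology sheaves.
Our first theorem undoes this for objects supported on curves.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro1}
Let $E$ be an exceptional object with one-dimensional support on a smooth projective surface.
Assume that, for $p \ne 0$, every curve in the support of $\cH^p(E)$ is a $(-2)$-curve.
Then a composition of spherical twists along line bundles on $(-2)$-curves and their inverses sends $E$ to a sheaf.
\end{thm}

The method has a parallel in Otani's work on Dynkin quivers \cite{O}.
Using \cite{KQ}, he identifies a simple tilt with a sequence of mutations, and carries conditions on the degrees of graded morphisms along a chain of tilts.
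We work with hearts of perverse sheaves.
There a simple tilt is a spherical twist, and the condition we carry is a bound on the degrees of the morphisms from $E$ to the simple objects.
Under (A) every such twist is realized by mutations, which leads to the following result.

\begin{thm}[Corollary \ref{cor:transitive}]\label{thm:intro2}
Let $X$ satisfy {\rm (A)}, and let $n$ be the rank of $K_0(X)$.
Then every exceptional collection of length $n$ in $\cD^b(X)$ is full, and $\Br_n \ltimes \ZZ^n$ acts transitively on these collections.
\end{thm}

No assumption is made on the number of points or on their position on the cubic.
The statement is false without (A), since the blow-up of ten general points has a non-full exceptional collection of length $n$ \cite{K2}.
For very general points on a smooth cubic, fullness also follows from \cite{BoK}.
As a further application we find generators of the autoequivalence group when $K_X^2 \ne 0$, and for all rational elliptic surfaces with a section (Corollary \ref{cor:aut}).

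The proof of Theorem \ref{thm:intro1} owes several ideas to other work.
Ishii--Uehara simplified complexes on chains of $(-2)$-curves by twists \cite{IU}, and Cao--Jiang treated torsion exceptional sheaves on certain weak del Pezzo surfaces of type $A$ \cite{CJ}.
Shortening a complex by simple tilts is the strategy of Hara--Wemyss \cite{HW}, and Shimpi relates infinite sequences of tilts to geometric hearts \cite{S1, S2}.
To pass beyond Dynkin configurations we adapt three devices from the manuscript \cite{OA} on Artin groups: the harmonic extension of an extreme layer, its comparison with subobjects, and the successive simplification of lower layers.
The parts of these arguments that we need are proved below.

Section \ref{sec:prelim} collects facts on mutations, twists and perverse hearts.
In Section \ref{sec:results} we state Theorem \ref{thm:main} and deduce the other results from it.
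Its proof occupies Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}
Let $X$ be a smooth projective surface over $\CC$, and let $\cD^b(X)$ be its bounded derived category of coherent sheaves.
We write $\Hom^p(E,F) = \Hom(E,F[p])$, and $\Hom^\bullet(E,F)$ for the total graded space.
Cohomology sheaves are denoted by $\cH^p$, and the extension closure of a class $\cS$ by $\ex{\cS}$.
For objects of rank zero, the Riemann--Roch theorem reads
\begin{equation}\label{eq:RR}
\chi(E,F) = -c_1(E) \cdot c_1(F).
\end{equation}
A {\em $(-m)$-curve} is a smooth rational curve of self-intersection $-m$.
A finite set of curves and its union are denoted by the same letter.

\subsection{Exceptional collections and mutations}
An object $E$ is {\em exceptional} if $\Hom^\bullet(E,E) = \CC$.
Its support is then connected.
A sequence $(E_1, \dots, E_n)$ of exceptional objects is an {\em exceptional collection} if $\Hom^\bullet(E_i,E_j) = 0$ for $i > j$, and it is {\em full} if it generates $\cD^b(X)$.
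A generator of $\Br_n$ replaces an adjacent pair $(E,F)$ by $(F, R_F E)$, where
\[
R_F E \longrightarrow E \longrightarrow \Hom^\bullet(E,F)^* \otimes F
\]
is an exact triangle.
The group $\ZZ^n$ acts by shifts, and {\em orbit} will mean $\Br_n \ltimes \ZZ^n$-orbit.
A full collection $(E_1, \dots, E_n)$ lies in the same orbit as $(E_2, \dots, E_n, E_1 \otimes \omega_X^{-1})$.

\begin{prop}[{\cite{KO}, \cite[Theorem 1.4]{IOU}}]\label{prop:base}
If $X$ is $\PP^2$, $\FF_0$, $\FF_1$ or $\FF_2$, then the exceptional collections of length ${\rm rank}\, K_0(X)$ form one orbit.
\qed
\end{prop}

\begin{prop}[{\cite{P}, \cite[Theorem 5.11]{Ku}}]\label{prop:Perling}
Let $X$ be rational.
Any exceptional basis of $K_0(X)$ can be transformed by mutations and sign changes into one which has three or four elements of rank one, and whose other elements have rank zero.
\qed
\end{prop}

\subsection{Spherical twists}
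An object $S$ is {\em spherical} if $S \otimes \omega_X \cong S$ and $\Hom^\bullet(S,S) = \CC \oplus \CC[-2]$.
It defines an autoequivalence $T_S$ with exact triangles
\[
\Hom^\bullet(S,F) \otimes S \to F \to T_S F, \qquad
T_S^{-1} F \to F \to \Hom^\bullet(F,S)^* \otimes S,
\]
and $T_S S \cong S[-1]$, see \cite{ST}.
For a set $\Gamma$ of $(-2)$-curves, let $\Tw_\Gamma$ be the group generated by the twists $T_{\cO_C(k)}$ with $C \in \Gamma$ and $k \in \ZZ$.
We write $\Tw(X)$ when $\Gamma$ consists of all $(-2)$-curves.
The following facts are standard (cf. \cite{IU, IOU}).
\begin{itemize}
\item For finite $\Gamma$ and $g \in \Tw_\Gamma$, the objects $gF$ and $F$ agree on $X \setminus \Gamma$.
\item On first Chern classes of objects of rank zero, $T_{\cO_C(k)}$ acts by the reflection $s_C(B) = B + (B \cdot C) C$.
We write $gB$ for the resulting action on ${\rm NS}(X)_\RR$.
\item $T_{\cO_C(k-1)} \circ T_{\cO_C(k)} \cong - \otimes \cO_X(C)$.
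\item The derived dual satisfies $(T_S F)^\vee \cong T_{S^\vee}^{-1}(F^\vee)$, so it takes $\Tw_\Gamma$-orbits of objects to $\Tw_\Gamma$-orbits.
\end{itemize}

\subsection{Perverse hearts and simple tilts}
Let $J$ be a negative definite set of $(-2)$-curves, possibly empty.
Its connected components are called {\em Dynkin configurations}.
Let $\pi \colon X \to X_J$ be the crepant contraction of $J$.
Let $\cT$ be the class of coherent sheaves $F$ with $R^1\pi_* F = 0$, and $\cF$ the class of coherent sheaves receiving no nonzero map from $\cT$.
Put $\cP_J \coloneqq \ex{\cF[1], \cT}$, and let $\cA_J \subset \cP_J$ consist of the objects supported on $J$.

\begin{prop}[{\cite[Section 3]{V}}]\label{prop:VdB}
The pair $(\cT, \cF)$ is a torsion pair, and the sheaves in $\cF$ are supported on $J$.
The category $\cP_J$ is the heart of a bounded $t$-structure, and $\cA_J$ is a Serre subcategory of finite length.
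For a component $\Delta$ of $J$ with fundamental cycle $Z$, the following hold.
\begin{enumerate}
\item The simple objects of $\cA_\Delta$ are $\omega_Z[1]$ and $\cO_C(-1)$ for $C \in \Delta$.
\item Let $R$ be the completed local ring of $X_J$ at $\pi(\Delta)$, and $\widehat X = X \times_{X_J} {\rm Spec}\, R$.
There are a module-finite $R$-algebra $\Lambda$ and an equivalence $\cD^b(\widehat X) \cong \cD^b({\rm mod}\, \Lambda)$ which takes perverse sheaves to modules and $\cA_\Delta$ onto the modules of finite length.
\qed
\end{enumerate}
\end{prop}

Cohomology with respect to $\cP_J$ is denoted by $H^p$.
Note that $\cO_x \in \cA_J$ for all $x \in J$.
By (ii), an object of $\cP_J$ whose support meets $\Delta$ has a simple quotient in $\cA_\Delta$.

The lattice $(K_0(\cA_\Delta), \chi)$ is an affine root lattice.
Its radical is the kernel of $c_1$, and is generated by $\delta = [\cO_x]$.
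A {\em root} is a class $\alpha$ with $\chi(\alpha,\alpha) = 2$.
There are finitely many roots modulo $\ZZ\delta$, and finitely many in the span of a proper subset of the simple objects.

Each simple object $S$ of $\cA_\Delta$ is spherical, and $T_S \in \Tw_\Delta$.
Indeed, $Z$ is reached from a single curve by steps $Z' \mapsto Z' + C$ with $Z' \cdot C = 1$.
At such a step $\Hom^\bullet(\cO_{Z'}, \cO_C(-1)) = \CC[-1]$, so $\cO_{Z'+C} \cong T_{\cO_C(-1)}^{-1} \cO_{Z'}$.
Finally $\omega_Z \cong \cO_Z \otimes \cO_X(Z)$.

For a simple object $S$ of a heart $\cB$, let ${}^\perp S$ and $S^\perp$ consist of the objects $F \in \cB$ with $\Hom(F,S) = 0$ and $\Hom(S,F) = 0$, respectively.
The {\em forward} and {\em backward simple tilts} are $\cB^\sharp_S \coloneqq \ex{S[1], {}^\perp S}$ and $\cB^\flat_S \coloneqq \ex{S^\perp, S[-1]}$.
The next well-known lemma plays the role of the identification of tilts with mutations in \cite{O}.

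\begin{lem}\label{lem:tilt}
For a simple object $S$ of $\cA_J$ we have $(\cP_J)^\sharp_S = T_S^{-1} \cP_J$ and $(\cP_J)^\flat_S = T_S \cP_J$.
The same holds for $\cA_J$.
\end{lem}
\begin{proof}
If $F \in {}^\perp S$, then $\Hom^\bullet(S,F)$ lies in degrees $0$ and $1$ by Serre duality, and $\Hom(S,F) \otimes S \to F$ is injective.
Hence $T_S F \in \cP_J$.
Since $T_S(S[1]) \cong S$, the heart $T_S((\cP_J)^\sharp_S)$ is contained in $\cP_J$, and so equals it.
The backward case is dual.
\end{proof}

We call the categories $g\cA_\Delta$ with $g \in \Tw_\Delta$ the {\em $\Delta$-hearts}.
By Lemma \ref{lem:tilt}, this class is closed under simple tilts.
For a $\Delta$-heart $\cB$, let $\theta_\cB$ be the linear form on $K_0(\cA_\Delta)$ with value $1$ on each simple object of $\cB$.
Since twists fix $\delta$, we have $\theta_\cB(\delta) > 0$.
A sequence of tilts $\cB_{m+1} = (\cB_m)^\sharp_{S_m}$ of $\Delta$-hearts is {\em green} if every $S_m$ lies in $\cB_0$.

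\begin{lem}\label{lem:green}
In a green sequence, $\cV_m \coloneqq \ex{S_0, \dots, S_{m-1}}$ is the torsion-free class of a torsion pair $(\cU_m, \cV_m)$ in $\cB_0$, and $\cB_m = \ex{\cV_m[1], \cU_m}$.
Every simple object of $\cB_m$ lies in $\cU_m$ or in $\cV_m[1]$.
The classes $[S_m]$ are pairwise distinct roots.
\end{lem}
\begin{proof}
We use induction on $m$.
The heart $\cB_{m+1}$ lies in $\ex{\cB_0[1], \cB_0}$.
It is therefore the tilt of $\cB_0$ at a torsion pair, whose torsion class is $\cU_{m+1} = \cU_m \cap {}^\perp S_m$.
An object of $\cU_m$ has a subobject in $\cU_{m+1}$ with quotient in $\ex{S_m}$, which gives the description of $\cV_{m+1}$.
The second assertion holds because $(\cV_m[1], \cU_m)$ is a torsion pair in $\cB_m$.
The third follows from $\theta_{\cB_m}(S_m) > 0 > \theta_{\cB_m}(S_l)$ for $l < m$.
\end{proof}

\begin{lem}[{cf. \cite{KO, IU}}]\label{lem:rigid}
If $E$ is exceptional, then $\Hom^1(H^i(E), H^j(E)) = 0$ for all $i$ and $j$.
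\end{lem}
\begin{proof}
Tensoring with $\omega_X$ preserves $\cP_J$, so $\Hom^p$ vanishes on $\cP_J$ for $p > 2$.
Hence the column $p = 1$ survives in the spectral sequence
\[
E_2^{p,q} = \bigoplus_i \Hom^p(H^i(E), H^{i+q}(E)) \Longrightarrow \Hom^{p+q}(E,E).
\]
The abutment is spanned by the identity, which is detected in $E_2^{0,0}$.
\end{proof}

\section{Main results}\label{sec:results}
All results of this section rest on the following statement, which is proved in Section \ref{sec:proof}.

\begin{thm}\label{thm:main}
Let $X$ be a smooth projective surface, and $E \in \cD^b(X)$ an exceptional object with one-dimensional support.
Assume that, for $p \ne 0$, every curve in $\Supp \cH^p(E)$ is a $(-2)$-curve.
Then $gE$ is a sheaf for some $g \in \Tw(X)$.
\end{thm}

In the rest of this section $X$ satisfies (A), $Y \in |-K_X|$ is an integral curve, and $\rho$ is the Picard number.
By adjunction, a negative curve other than $Y$ is either a $(-1)$-curve meeting $Y$ once or a $(-2)$-curve disjoint from $Y$.
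Contracting a $(-1)$-curve preserves (A), and the centre of the blow-up lies on the image of $Y$.
The surfaces with $\rho \le 2$ are those of Proposition \ref{prop:base}.

\begin{cor}\label{cor:rank0}
Every exceptional object of rank zero on $X$ is isomorphic to $g(\cO_e(k))[m]$ for some $(-1)$-curve $e$, some $g \in \Tw(X)$ and some $k, m \in \ZZ$.
\end{cor}
\begin{proof}
Let $E$ be such an object and $E|_Y$ its derived restriction.
The triangle $E \otimes \omega_X \to E \to E|_Y$ and Serre duality give $\Hom_Y^\bullet(E|_Y, E|_Y) = \CC \oplus \CC[-1]$.
On an integral curve of arithmetic genus one, a perfect complex with this property is a shift of a stable vector bundle or of the structure sheaf of a smooth point \cite[Proposition 4.13]{BuK}.
After a shift we thus have $E|_Y \cong \cO_y$.
Near $y$ it follows that $E \cong \cO_X/(f)$, where $f|_Y$ has a simple zero.
So $\Supp E$ consists of an integral curve $e$ with $e \cdot Y = 1$ and of curves disjoint from $Y$.
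At the generic point of $e$, the object $E$ is a sheaf of length one.

Let $C$ be a curve in the support of a cohomology sheaf $H$ of $E$.
Let $A \subset H$ be the largest subsheaf supported on the union of $C$ and a finite set.
Then $\Hom(A, H/A) = 0$, and $\Hom^2(H/A, A) = 0$ by Serre duality.
Moreover $\Hom^1(H,H) = 0$ by Lemma \ref{lem:rigid} with $J = \emptyset$.
Hence both maps in
\[
\Hom(H, H/A) \longrightarrow \Hom^1(H,A) \longrightarrow \Hom^1(A,A)
\]
are surjective, while their composite factors through $\Hom(A,H/A)$.
Thus $\Hom^1(A,A) = 0$, and $C^2 < 0$ by \eqref{eq:RR}.
Therefore $e$ is a $(-1)$-curve and the other components are $(-2)$-curves.

By Theorem \ref{thm:main} we may assume that $E$ is a sheaf.
It is pure, since a subsheaf $\cO_x$ would give a non-scalar endomorphism $E \to \cO_x \to E$.
Its cycle is $e + B$, where $B$ is an effective sum of $(-2)$-curves.
If $B = 0$, then $E$ is a line bundle on $e$.

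Suppose $B \ne 0$.
Connectedness gives $c_1(E) \cdot e \ge 0$.
As $c_1(E)^2 = -1$, some component $C$ of $B$ has $c_1(E) \cdot C < 0$.
The largest $\cO_C$-submodule of $E$ is a nonzero vector bundle on $C$.
Let $S$ be a line bundle summand of it of maximal degree.
Then $\Hom(S,E) \otimes S \to E$ is injective.
We also have $\Hom(E,S) = 0$, because $E$ has only scalar endomorphisms.
Hence $T_S E$ is a sheaf, and its cycle $e + B + (c_1(E) \cdot C) C$ is smaller.
We conclude by induction.
\end{proof}

The next lemma is a variant of Noether's untwisting argument.

\begin{lem}\label{lem:Noether}
Let $\Sigma$ be a nonempty set of $(-1)$-curves which contains every $(-1)$-curve $e'$ such that $e \cdot e' \le 1$ for some $e \in \Sigma$.
If $C$ is a $(-1)$-curve or a $(-2)$-curve, then $e \cdot C \le 1$ for some $e \in \Sigma$.
\end{lem}
\begin{proof}
Suppose that $e \cdot C \ge 2$ for all $e \in \Sigma$, and put $\epsilon = -K_X \cdot C \in \{0,1\}$.
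Then $(e + C)^2 \ge 1 + \epsilon = -K_X \cdot (e + C)$.
The Hodge index theorem gives $K_X^2 \le 2$, that is, $\rho \ge 8$.
A surface satisfying (A) with Picard number at least three dominates $\PP^2$, since the blow-up of $\FF_0$ or $\FF_2$ at a point of an integral anticanonical curve dominates $\FF_1$.
So there are birational morphisms $X \to \PP^2$ contracting a member of $\Sigma$.

Choose one for which $d = \ell \cdot C$ is minimal, where $\ell$ is the pull-back of a line.
The $(-1)$-curves which it contracts are pairwise disjoint, so all of them belong to $\Sigma$.
The curve $C$ is not contracted, since $(e + C)^2 > 0$.
Write $C = d\ell - \sum_{i=1}^r m_i e_i$, where the $e_i$ are the total transforms of the exceptional curves, and order the blow-ups so that $m_1 \ge \dots \ge m_r$.
Then $e_r \in \Sigma$, so $d \ge m_1 \ge m_r \ge 2$.
From $\sum m_i = 3d - \epsilon$ and $\sum m_i^2 = d^2 + 2 - \epsilon$ we obtain
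\[
d^2 < \sum m_i^2 \le m_1(m_1 - m_3) + m_2(m_2 - m_3) + 3dm_3 \le d(m_1 + m_2 + m_3).
\]
Thus $\alpha = \ell - e_1 - e_2 - e_3$ has $\alpha \cdot C < 0$.
Since $d \ge 2$, the class $\alpha$ is not effective.

The blow-up of the first three points is a weak del Pezzo surface.
Its negative curves have classes among $e_i$, $e_i - e_j$ and $\ell - e_i - e_j$.
So $\ell + \alpha$ is nef on it, and defines a birational morphism to $\PP^2$, the quadratic transformation.
The resulting morphism $X \to \PP^2$ contracts $e_r$, and $(\ell + \alpha) \cdot C < d$.
This is a contradiction.
\end{proof}

\begin{cor}\label{cor:transitive}
The exceptional collections of length $n = \rho + 2$ in $\cD^b(X)$ form one orbit.
In particular, all of them are full.
\end{cor}
\begin{proof}
We use induction on $\rho$, and may assume $\rho \ge 3$ by Proposition \ref{prop:base}.
For the contraction $f \colon X \to X'$ of a $(-1)$-curve $e$, we have Orlov's decomposition $\cD^b(X) = \langle \cO_e(-1), Lf^* \cD^b(X') \rangle$.

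Let $G$ be the image of $\cO_e(-1)$ under an autoequivalence.
In a collection of length $n$ containing $G$, we can move $G$ to the first place by mutating other terms.
The remaining terms then lie in a category equivalent to $\cD^b(X')$.
By induction, all such collections are full and lie in one orbit $\Omega(G)$.
We have $\Phi \Omega(G) = \Omega(\Phi G)$ for every autoequivalence $\Phi$, and $\Omega(G \otimes \omega_X^{-1}) = \Omega(G)$.
Hence $\Omega_e \coloneqq \Omega(\cO_e(k))$ is independent of $k$, and is preserved by tensoring with line bundles.

First, let $e' \ne e$ be a $(-1)$-curve with $e \cdot e' \le 1$.
We show that $\Omega_e = \Omega_{e'}$.
If $e \cdot e' = 0$, contracting both curves gives a full collection containing $\cO_e(-1)$ and $\cO_{e'}(-1)$.
If $e \cdot e' = 1$, then $f(e')$ is a fibre of a ruling of $X'$, so some full collection begins with $(\cO_e(-1), \cO_X(-e-e'), \cO_X)$.
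The spaces $\Hom^\bullet(\cO_e(-1), \cO_X(-e-e'))$ and $\Hom^\bullet(\cO_X(-e'), \cO_X)$ are one-dimensional.
Two mutations therefore turn this triple into
\[
(\cO_X(-e-e'), \cO_X(-e'), \cO_X) \quad \text{and then} \quad (\cO_X(-e-e'), \cO_X, \cO_{e'}[-1]).
\]

Secondly, let $C$ be a $(-2)$-curve with $e \cdot C \le 1$.
We show that $T_{\cO_C(k)}$ preserves $\Omega_e$.
If $e \cdot C = 0$, the twist fixes $\cO_e$.
If $e \cdot C = 1$, conjugation by powers of $\cO_X(e)$ reduces us to $k = -1$.
Now $f(C)$ is a $(-1)$-curve, and
\[
T_{\cO_C(-1)}^{-1} \cO_e \cong \cO_{C+e} \cong Lf^* \cO_{f(C)}.
\]
This object lies in a full collection together with $\cO_e(-1)$, which proves the assertion.

Apply Lemma \ref{lem:Noether} to the set of $(-1)$-curves $e'$ with $\Omega_{e'} = \Omega_e$.
It shows that $\Omega = \Omega_e$ is independent of $e$ and is preserved by $\Tw(X)$.
Finally, take any exceptional collection of length $n \ge 5$.
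Its Gram matrix is unimodular, so its classes form a basis of $K_0(X)$.
By Proposition \ref{prop:Perling}, after mutations it has a term of rank zero.
By Corollary \ref{cor:rank0} this term is a shift of some $g(\cO_e(k))$, so the collection lies in $g\Omega = \Omega$.
\end{proof}

An equivalence is {\em standard} if it is composed of an isomorphism of surfaces, tensoring with a line bundle, and a shift.
Statements like the following were obtained in \cite{IU, BrP, U} for chains of $(-2)$-curves and for fibres of type $I_m$.

\begin{cor}\label{cor:aut}
If $K_X^2 \ne 0$, then the autoequivalence group of $\cD^b(X)$ is generated by $\Tw(X)$ and the standard autoequivalences.
If $X$ is a relatively minimal rational elliptic surface with a section, it is generated by these and the relative Fourier--Mukai transforms.
\end{cor}
\begin{proof}
We claim that an equivalence $\Phi \colon \cD^b(X_1) \to \cD^b(X_2)$ between surfaces satisfying (A), with $\Phi \pt = \pm \pt$, is standard up to $\Tw(X_2)$.
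For $\rho \le 2$ this is \cite{BO} if one of the surfaces is del Pezzo, and \cite{BrP} if both are $\FF_2$.

Let $\rho \ge 3$.
By Corollary \ref{cor:rank0} we may assume that $\Phi(\cO_{e_1}(-1)) \cong \cO_{e_2}(-1)$ for $(-1)$-curves $e_i \subset X_i$.
Let $f_i \colon X_i \to X_i'$ contract $e_i$ to $y_i$.
Then $\Phi$ induces an equivalence $\cD^b(X_1') \to \cD^b(X_2')$, to which we apply induction.
The $(-2)$-curves of $X_2'$ avoid $y_2$, so twists and line bundles on $X_2'$ lift to autoequivalences fixing $\cO_{e_2}(-1)$.
We may thus assume that the induced equivalence is $u_*[m]$ for an isomorphism $u$.

We have $\Hom^\bullet(\cO_{e_i}(-1), \cO_{X_i}) = \CC[-1]$, and $\Hom^\bullet(\cO_{e_i}(-1), Lf_i^* \cO_y) \ne 0$ exactly for $y = y_i$.
Hence $m = 0$ and $u(y_1) = y_2$, so $\Phi$ sends points outside $e_1$ to points.
As $\Phi$ commutes with Serre functors, $\Phi(\cO_{e_1}) \cong \cO_{e_2}$.
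The points of $e_i$ are the cones of the nonzero maps $\cO_{e_i}(-1) \to \cO_{e_i}$.
So $\Phi$ sends all points to points, and is standard by \cite[Corollary 5.23]{H}.
This proves the claim.

An autoequivalence $\Phi$ commutes with multiplication by $[\cO_Y] = 1 - [\omega_X]$ on $K_0(X)$.
The square of this operator is $v \mapsto {\rm rank}(v) K_X^2 \pt$.
If $K_X^2 \ne 0$, the claim therefore applies.
In the elliptic case, $\Phi$ preserves the image $\ZZ[\cO_Y] \oplus \ZZ\pt$ of the operator.
By \cite{B}, every primitive vector of this lattice is, up to sign, the image of $\pt$ under a relative Fourier--Mukai transform.
The source of this transform is $\cD^b(X)$ because $X$ has a section.
Composing $\Phi$ with the inverse of such a transform, we can apply the claim again.
\end{proof}

\begin{rem}
The Hirzebruch surfaces $\FF_m$ with $m \ge 3$ do not satisfy (A).
The Bondal--Polishchuk conjecture for them is not settled by our method.
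\end{rem}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
The argument has two stages.
On a Dynkin configuration, simple tilts make $E$ as short as it is on the neighbouring curves (Proposition \ref{prop:Dynkin}).
For an arbitrary configuration, we minimize the top cohomology of $E$ modulo negative definite subsets, and show that the minimum is zero (Proposition \ref{prop:shorten}).

\subsection{Change of Weyl chamber}
Let $J$ be a negative definite set of $(-2)$-curves, and $\theta$ a linear form on ${\rm NS}(X)_\RR$.
We write $\theta(F) = \theta(c_1(F))$.
A nonzero object $P \in \cA_J$ with $\theta(P) = 0$ is {\em $\theta$-semistable} (resp. {\em $\theta$-stable}) if $\theta(A) \le 0$ (resp. $\theta(A) < 0$) for all subobjects $0 \ne A \subsetneq P$.
Together with zero, the semistable objects form an abelian category whose simple objects are the stable ones.
Part (ii) below is a form of the reflection of stability parameters in \cite{SY}.

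\begin{lem}\label{lem:Weyl}
There is $g \in \Tw_J$ with the following properties.
\begin{enumerate}
\item $\theta(gC) \le 0$ for all $C \in J$.
\item For $x \in J$, the object $g\cO_x$ lies in $\cA_J$ and is $\theta$-semistable.
It is $\theta$-stable if $x$ lies on only one curve $C \in J$ and $\theta(gC) < 0$.
\item Let $F$ have support of dimension at most one, with $H^p(F) = 0$ for $p > t$.
Then $M = H^t(F)$ has a subobject $L \in \cA_J$ such that
\[
\theta(M/L) \le \theta\bigl(g\, c_1(\cH^t(g^{-1}F))\bigr).
\]
\end{enumerate}
\end{lem}
\begin{proof}
We use induction on the number of positive roots of the finite root system of $J$ on which $\theta$ is positive.

If there are none, take $g = {\rm id}$.
A subobject $A \ne 0$ of $\cO_x$ in $\cA_J$ is a sheaf, so $\theta(A) \le 0$.
In the situation of the second sentence of (ii), equality forces $x$ to be an isolated point of $\Supp A$.
The summand of $A$ supported away from $x$ maps to zero in $\cO_x$, hence vanishes.
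Since zero-dimensional sheaves at $x$ lie in $\cA_J$, we get $A = \cO_x$.
For (iii), take $L = \cH^{-1}(M)[1]$, so that $M/L = \cH^t(F)$.

Otherwise choose $C \in J$ with $\theta(C) > 0$, and put $S = \cO_C(-1)$.
The induction hypothesis applies to $\theta' = \theta \circ s_C$ and gives an element $g'$.
Put $g = T_S g'$.
Then (i) is clear.

Let $P = g'\cO_x$.
Since $\theta'(S) < 0$, we have $P \in {}^\perp S$, so $g\cO_x \in \cA_J$ by Lemma \ref{lem:tilt}.
A subobject $A \ne 0$ of $P$ in $(\cA_J)^\sharp_S$ lies in ${}^\perp S$.
In $\cA_J$, the map $A \to P$ has a nonzero image $A'$ and a kernel $S^{\oplus r}$.
Thus $\theta'(A) = \theta'(A') + r\theta'(S)$.
It follows that $P$ remains $\theta'$-semistable, or $\theta'$-stable, in the tilted heart.
Applying $T_S$ gives (ii).

For (iii), put $\overline M = M / (\Hom(S,M) \otimes S) \in S^\perp$.
By Lemma \ref{lem:tilt}, the object $T_S^{-1}F$ has no perverse cohomology above degree $t$, and its cohomology in degree $t$ is $M' = T_S^{-1} \overline M$.
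Let $L' \subset M'$ be given by induction.
The object $T_S L'$ has cohomology in degrees $0$ and $1$.
Here $H^0(T_S L')$ is a subobject of $\overline M$, and $H^1(T_S L') = S^{\oplus r}$ for some $r$.
The preimage $L \subset M$ of $H^0(T_S L')$ satisfies
\[
\theta(M/L) = \theta'(M'/L') - r\theta(C) \le \theta'(M'/L'),
\]
and (iii) follows.
\end{proof}

\subsection{Degrees of morphisms}
From now on, $E$ denotes an exceptional object with one-dimensional support.
Put
\[
I(E,F) \coloneqq \{ k \in \ZZ \mid \Hom^k(E,F) \ne 0 \}, \qquad I(E,x) \coloneqq I(E,\cO_x).
\]
For a class $\cB$ of objects, $I(E,\cB)$ is the union of the sets $I(E,F)$ with $F \in \cB$.
We have $I(E,x) \subset [a,b]$ if and only if $E$ is represented near $x$ by a complex of free modules in degrees $[-b,-a]$.
The condition $k \in I(E,x)$ is closed in $x$, and $I(E^\vee,x) = -I(E,x)$.
A {\em punctured neighbourhood} of a closed set $\Delta$ is a set $U \setminus \Delta$ with $U \supset \Delta$ open.

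\begin{lem}\label{lem:ends}
Let $\Delta$ be a Dynkin configuration and $\cB$ a $\Delta$-heart, or let $\Delta = \{x\}$ and $\cB = \ex{\cO_x}$.
Suppose that $I(E,\cB) \subset [a,b]$ with $a < b$.
Suppose also that, for $y$ in a punctured neighbourhood of $\Delta$, the set $I(E,y)$ lies in an interval of length less than $b - a$.
Then no simple object $S \in \cB$ satisfies $\{a,b\} \subset I(E,S)$.
\end{lem}
\begin{proof}
In the first case we may assume $\cB = \cA_\Delta$ after twisting $E$, and we use Proposition \ref{prop:VdB} (ii) with $J = \Delta$.
In the second case we take $\pi = {\rm id}$ and $\Lambda = \widehat\cO_{X,x}$.
The minimal complex $P^\bullet$ of projective $\Lambda$-modules representing $E$ lies in degrees $[-b,-a]$.

If $\{a,b\} \subset I(E,S)$, then the projective cover of $S$ is a summand of both $P^{-b}$ and $P^{-a}$.
Its identity defines a chain map $P^\bullet \to P^\bullet[b-a]$, which is not null-homotopic by minimality.
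Put $\cE^k = R^k\pi_*(E^\vee \otimes E)$.
We have shown that $\cE^{b-a}$ has a nonzero stalk at $\pi(\Delta)$.
By assumption it vanishes on a punctured neighbourhood of this point, so it has a nonzero global section.
All the sheaves $\cE^k$ have support of dimension at most one, so the Leray spectral sequence degenerates.
Hence $\Hom^{b-a}(E,E) \ne 0$, a contradiction.
\end{proof}

\begin{cor}\label{cor:point}
If $I(E,y) \subset [a_0,b_0]$ on a punctured neighbourhood of a point $x$, then $I(E,x) \subset [a_0,b_0]$.
\end{cor}
\begin{proof}
We may assume $x \in \Supp E$.
Let $a$ and $b$ be the minimum and maximum of $I(E,x)$.
They differ because $E$ has rank zero.
For $y \ne x$ near $x$ we have $I(E,y) \subset [a,b] \cap [a_0,b_0]$.
By Lemma \ref{lem:ends}, this intersection is all of $[a,b]$.
\end{proof}

\subsection{Dynkin configurations}
Let $\Delta$ be a Dynkin configuration, and let $\cB_0$ be a $\Delta$-heart satisfying the assumptions of Lemma \ref{lem:ends} for $[a,b]$.
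As long as $\cB_m$ has a simple object $S_m$ with $b \in I(E,S_m)$, choose one and put $\cB_{m+1} = (\cB_m)^\sharp_{S_m}$.
We call this the {\em tilting process} for $[a,b]$.

\begin{lem}\label{lem:process}
The tilting process is a green sequence.
If it stops at $\cB_m$, then $I(E,\cB_m) \subset [a,b-1]$.
If it does not stop, then $I(E, g\cO_x) \subset [a+1,b]$ for some $g \in \Tw_\Delta$ and $x \in \Delta$.
\end{lem}
\begin{proof}
Suppose inductively that the first $m$ tilts are green, that $I(E,\cB_m) \subset [a,b]$, and that $I(E,\cV_m) \subset [a+1,b]$.
Then $b \notin I(E,\cV_m[1])$, so $S_m \in \cU_m$ by Lemma \ref{lem:green}.
By Lemma \ref{lem:ends} we have $a \notin I(E,S_m)$, so $I(E,S_m[1]) \subset [a,b-1]$.
The three properties thus pass to $m+1$.
This proves the first two assertions.

Suppose that the process is infinite.
We may assume $\cB_0 = \cA_\Delta$.
Let $\theta \ne 0$ be a limit point of the forms $\theta_{\cB_m} / \| \theta_{\cB_m} \|$.
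Then $\theta(\delta) \ge 0$, and $\theta(S_l) \le 0$ for all $l$.
The distinct positive roots $[S_l]$ include $\alpha + j\delta$ for a fixed $\alpha$ and arbitrarily large $j$.
Hence $\theta(\delta) = 0$, and $\theta$ comes from a linear form on ${\rm NS}(X)_\RR$.
By Lemma \ref{lem:Weyl}, there are infinitely many pairwise non-isomorphic $\theta$-stable objects $P_1, P_2, \dots$ in $\cB_0$ of the form $g\cO_x$.

Assume that each of them admits a nonzero map $u_i \colon E \to P_i[a]$.
Let $F \subset P_1 \oplus \dots \oplus P_r$ be a minimal subobject such that $u = (u_1, \dots, u_r)$ factors through $F[a]$.
Since $a \notin I(E,\cV_m)$, minimality gives $F \in \cU_m$ for every $m$.
Therefore $\theta(F) \ge 0$, so $F$ is semistable and is the sum of some of the $P_i$.
As all $u_i$ are nonzero, $F$ is the whole sum.

Consequently, for each simple object $S \in \cB_0$, composition with $u$ embeds $\bigoplus_{i \le r} \Hom(P_i,S)$ into $\Hom^a(E,S)$.
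Every $P_i$ has a simple quotient, so $r \le \sum_S \dim \Hom^a(E,S)$.
This fails for large $r$.
Hence $a \notin I(E,P_i)$ for some $i$.
\end{proof}

\begin{lem}\label{lem:heart}
If $I(E,x) \subset [a,b]$ for all $x \in \Delta$, then $I(E,\cB) \subset [a,b]$ for some $\Delta$-heart $\cB$.
\end{lem}
\begin{proof}
Let $\cL$ be the line bundle of a divisor supported on $\Delta$ which has positive degree on each curve of $\Delta$.
Then $\cB^\pm \coloneqq \cA_\Delta \otimes \cL^{\pm j}$ are $\Delta$-hearts.
For a sheaf $F$ supported on $\Delta$, the complex $E^\vee \otimes F$ has cohomology sheaves in degrees $[a,b]$, so $I(E,F) \subset [a,b+1]$.
For $j \gg 0$ we have $\Hom^{b+1}(E, F \otimes \cL^j) = 0$ by Serre vanishing.
If $F$ is pure of dimension one, we also have $\Hom^a(E, F \otimes \cL^{-j}) = \Hom(\cH^{-a}(E), F \otimes \cL^{-j}) = 0$ for $j \gg 0$.
By Proposition \ref{prop:VdB} (i), for large $j$ we obtain
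\[
I(E,\cB^-) \subset [a,b+1], \qquad b+1 \notin I(E,\cB^+).
\]
Moreover $\cT \otimes \cL^{2j} \subset \cT$, because $\cL^{2j}$ is relatively globally generated.
Hence $\cB^+ \subset \ex{\cB^-[1], \cB^-}$, so $\cB^+ = \ex{\cV[1], \cU}$ for a torsion pair $(\cU,\cV)$ in $\cB^-$.

Run the tilting process for $[a,b+1]$ from $\cB_0 = \cB^-$.
We claim that $S_m \in \cV$ for all $m$.
By induction $\cV_m \subset \cV$, so $\cU \subset \cU_m$.
The $(\cU,\cV)$-decomposition of $S_m$ then has all its terms in $\cU_m \subset \cB_m$.
Since $S_m$ is simple in $\cB_m$, it lies in $\cU$ or in $\cV$.
The first case is excluded by $b+1 \in I(E,S_m)$.

Thus $\theta_{\cB^-}(S_m) > 0 > \theta_{\cB^+}(S_m)$.
Both forms are positive on $\delta$, so only finitely many roots satisfy these inequalities.
The process therefore stops, and Lemma \ref{lem:process} gives the required heart.
\end{proof}

Consider the curves in $\Supp E$ which meet $\Delta$ but do not belong to it.
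Let $I_\Delta(E)$ be the smallest interval containing $I(E,y)$ for a general point $y$ of each of them.
It is unchanged under $\Tw_\Delta$, and it contains $I(E,y)$ on a punctured neighbourhood of $\Delta$.
An exceptional object cannot be supported in $\Delta$, since $\omega_X$ is trivial near $\Delta$.
So $I_\Delta(E)$ is empty only when $\Supp E \cap \Delta = \emptyset$.

\begin{prop}\label{prop:Dynkin}
There is $g \in \Tw_\Delta$ such that $I(gE, \cA_\Delta) \subset I_\Delta(E)$.
\end{prop}
\begin{proof}
We use induction on the number of curves in $\Delta$, and may assume that $I_\Delta(E) = [a_0,b_0]$ is nonempty.
Call an interval {\em attainable} if, for some $g \in \Tw_\Delta$, it contains $I(gE,x)$ for all $x \in \Delta$.
By Lemma \ref{lem:heart}, this holds exactly when it contains $I(E,\cB)$ for some $\Delta$-heart $\cB$.
By semicontinuity, every attainable interval contains $[a_0,b_0]$.

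Let $[a,b]$ be a minimal attainable interval, and suppose $a < a_0$.
By minimality, the tilting process for $[a,b]$ does not stop.
After twisting $E$, Lemma \ref{lem:process} gives $I(E,x) \subset [a+1,b]$ for one point $x \in \Delta$.
The same inclusion then holds at a general point of some curve $C \in \Delta$.

Each connected component $\Delta'$ of $\Delta \setminus \{C\}$ now has $I_{\Delta'}(E) \subset [a+1,b]$.
By induction, after applying elements of the groups $\Tw_{\Delta'}$, we have $I(E,x) \subset [a+1,b]$ at all points of these components.
Corollary \ref{cor:point} extends the inclusion to the finitely many remaining points of $C$.
So $[a+1,b]$ is attainable, a contradiction.
Thus $a = a_0$.
The same argument for $E^\vee$ gives $b = b_0$.
\end{proof}

\subsection{Arbitrary configurations}
We first remove certain simple subobjects from the perverse cohomology, starting from the lowest degree.

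\begin{prop}\label{prop:socle}
Let $J$ be a negative definite set of $(-2)$-curves, and suppose that $I(E,x) \subset [a,b]$ for all $x \in X$.
After replacing $E$ by $gE$ for some $g \in \Tw_J$, we have $I(E,\cA_J) \subset [a,b]$ and the following property:
\begin{itemize}
\item[(S)] If $S \in \cA_J$ is simple and $\Hom^\bullet(S, H^q(E)) = 0$ for all $q < p$, then $\Hom(S, H^p(E)) = 0$.
\end{itemize}
\end{prop}
\begin{proof}
Apply Proposition \ref{prop:Dynkin} to each component of $J$.
Then $I(E,\cA_J) \subset [a,b]$, and $H^p(E) = 0$ for $p > t \coloneqq -a$.
Property (S) can be arranged separately on each component $\Delta$ which meets $\Supp E$.

Let $p_0$ be the least $p$ such that $\Supp H^p(E)$ meets $\Delta$, and let $b_0 = \max I_\Delta(E)$.
Over the local ring of a curve, $E$ is a sum of shifted torsion modules, and a module in degree $q$ contributes $\{-q, 1-q\}$ to $I(E,y)$ at a general point $y$ of the curve.
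Hence $p_0 \le 1 - b_0$.
For a simple object $S \in \cA_\Delta$ we get
\[
\Hom(S, H^{p_0}(E)) = \Hom^{p_0}(S,E) = \Hom^{2-p_0}(E,S)^* = 0,
\]
since $2 - p_0 > b_0$.
So (S) holds on $\Delta$ for $p \le p_0$.

We now treat $p = p_0 + 1, \dots, t$ in turn.
Let $\cS$ be the set of simple objects $S \in \cA_\Delta$ with $\Hom^\bullet(S, H^q(E)) = 0$ for all $q < p$.
By Serre duality it omits the simple quotients of $H^{p_0}(E)$, so it is a proper subset.
Suppose that $S \in \cS$ embeds in $H^p(E)$.
The embedding lifts to a map $S[-p] \to E$.
If $a \in I(E,S)$, then $H^t(E)$ surjects onto $S$, and the composite $E \to S[-t] \to E[p-t]$ is nonzero on cohomology.
As $E$ is exceptional, it is an isomorphism.
This makes $E$ a summand of $S[-t]$, which is absurd.

So $a \notin I(E,S)$, and $I(T_S E, \cA_\Delta) = I(E, (\cA_\Delta)^\sharp_S) \subset [a,b]$.
The functor $T_S$ fixes $\tau_{<p} E$, and it preserves the objects with perverse cohomology in degrees at least $p$.
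Replacing $E$ by $T_S E$ therefore changes neither $\cS$ nor $H^q(E)$ for $q < p$.
We repeat this replacement as long as possible.

It remains to see that this ends.
Keeping $E$ fixed and tilting the heart instead, we obtain a sequence $\cB_{m+1} = (\cB_m)^\sharp_{S_m}$ with $\cB_0 = \cA_\Delta$ and $\Hom^p(S_m,E) \ne 0$.
Each $S_m$ lies in the triangulated category generated by $\cS$.
If $S_0, \dots, S_{m-1}$ lie in $\cB_0$, then $\Hom^{p-1}(-,E)$ vanishes on them.
Hence $S_m \notin \cV_m[1]$, and $S_m \in \cB_0$ by Lemma \ref{lem:green}.
The sequence is thus green.
It is finite because the span of $\cS$ contains only finitely many roots.
\end{proof}

For a negative definite set $J$ and a $\QQ$-divisor $B$, let $B^J$ be the unique $\QQ$-divisor which agrees with $B$ outside $J$ and has $B^J \cdot C = 0$ for all $C \in J$.
This is the geometric counterpart of the harmonic extension in \cite{OA}.
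We use two standard facts on intersection matrices.
\begin{itemize}
\item[(N1)] A $\QQ$-divisor supported on $J$ which has non-positive degree on each $C \in J$ is effective.
In particular, $B^J$ is effective if $B$ is.
\item[(N2)] A connected set of curves is negative definite if it is the support of an effective $\QQ$-divisor which has non-positive degree on each of the curves and negative degree on one.
\end{itemize}

\begin{prop}\label{prop:shorten}
Let $\Gamma$ be a finite set of $(-2)$-curves.
Suppose that $I(E,x) \subset [a,b]$ for all $x \in X$, and that $a \notin I(E,x)$ for $x \notin \Gamma$.
Then there is $g \in \Tw_\Gamma$ such that $I(gE,x) \subset [a+1,b]$ for all $x \in X$.
\end{prop}
\begin{proof}
Put $t = -a$.
Let $\Xi$ be the set of objects $F$ in the $\Tw_\Gamma$-orbit of $E$ with $I(F,x) \subset [a,b]$ for all $x$.
We have to find $F \in \Xi$ with $\cH^t(F) = 0$.

For $F \in \Xi$, let $B(F)$ be the one-dimensional cycle of the sheaf $\cH^t(F)$.
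It is an effective divisor supported on $\Gamma$.
For a negative definite subset $J \subset \Gamma$, define the {\em height} of $(F,J)$ as the sum of the coefficients of $B(F)^J$.
Heights are non-negative rational numbers with bounded denominators.
Choose a pair of minimal height, and among these one with $\# J$ minimal.
We rename it $(E,J)$ and put $h = B(E)^J$.

\smallskip
{\em Step 1. The divisor $h$ is nef.}
Suppose $h \cdot C < 0$ for a curve $C$.
Then $C$ is a component of $h$, and $C \in \Gamma \setminus J$.
Let $G$ be the connected component of $J' = J \cup \{C\}$ containing $C$.
A curve of $J$ which meets $\Supp h$ is a component of $h$, so $G \subset \Supp h$.
By (N2), applied to the part of $h$ on $G$, the set $J'$ is negative definite.
By (N1), the divisor $h - B(E)^{J'}$ is effective, and it is nonzero.
This contradicts the minimality of the height.

\smallskip
{\em Step 2. If $g \in \Tw_J$ and $gE \in \Xi$, then $B(gE) - h$ is supported on $J$ and has a positive coefficient along every $C \in J$.}
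The divisors $B(gE)$ and $h$ agree outside $J$.
If $c$ is the coefficient of their difference along $C$, then
\[
B(gE)^{J \setminus \{C\}} = h + c \cdot C^{J \setminus \{C\}}.
\]
So $c < 0$ would give a smaller height, and $c = 0$ the same height with a smaller set.

\smallskip
{\em Step 3. A lower bound for Euler characteristics.}
Apply Proposition \ref{prop:socle}.
The new object still lies in $\Xi$ and gives the same $h$.
We may thus assume that $I(E,\cA_J) \subset [a,b]$ and that (S) holds.
In particular $H^p(E) = 0$ for $p > t$.
Put $M = H^t(E)$.
If $M = 0$, then $\cH^t(E) = 0$ and we are done.
Assume $M \ne 0$.

Let $L$ range over the subobjects of $M$ which lie in $\cA_J$, including zero.
Let $p$ be minimal such that $\Hom^\bullet(M/L, H^p(E)) \ne 0$ for some $L$.
It exists since $\Hom(M,M) \ne 0$.
Put $N = H^p(E)$.

A composition factor $S$ of any $L$ is the kernel of a surjection $M/L_1 \to M/L_2$ between two such quotients.
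Hence $\Hom^\bullet(S, H^q(E)) = 0$ for $q < p$, and (S) gives $\Hom(S,N) = 0$.
So $\Hom(L,N) = 0$.
Since $\Hom^1(M,N) = 0$ by Lemma \ref{lem:rigid}, we obtain $\Hom^1(M/L, N) = 0$ for every $L$.
Define a linear form by $\theta(B) = -c_1(N) \cdot B$.
As $\Hom^\bullet(M/L,N)$ lies in degrees $0$ and $2$, equation \eqref{eq:RR} yields
\begin{equation}\label{eq:positive}
\theta(M/L) \ge 0 \ \text{ for all } L, \qquad \theta(M/L) > 0 \ \text{ for some } L.
\end{equation}

\smallskip
{\em Step 4. The contradiction.}
The class $c_1(N)$ is the sum of an effective divisor and a divisor supported on $J$.
By Step 1, $\theta(h) \le 0$.
If $\theta$ vanishes on all curves of $J$, then $\theta(M/L) = \theta(h) \le 0$ for every $L$, contrary to \eqref{eq:positive}.

Otherwise, take $g \in \Tw_J$ from Lemma \ref{lem:Weyl}.
By part (ii) of that lemma, $I(g^{-1}E, x) = I(E, g\cO_x) \subset [a,b]$ for $x \in J$, so $g^{-1}E \in \Xi$.
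By Step 2, $B(g^{-1}E) = h + \sum_{C \in J} c_C C$ with all $c_C > 0$.
We have $gh = h$.
The numbers $\theta(gC)$ are non-positive by part (i), and they are not all zero.
Part (iii) now gives a subobject $L$ with
\[
\theta(M/L) \le \theta(h) + \sum_{C \in J} c_C\, \theta(gC) < 0.
\]
This again contradicts \eqref{eq:positive}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Gamma$ be the set of $(-2)$-curves in $\Supp E$.
At all but finitely many points outside $\Gamma$, the object $E$ is a sheaf of projective dimension at most one.
By Corollary \ref{cor:point}, $I(E,x) \subset [0,1]$ for all $x \notin \Gamma$.
Choose $a \le 0$ and $b \ge 1$ with $I(E,x) \subset [a,b]$ for all $x$.
Repeated use of Proposition \ref{prop:shorten} raises $a$ to $0$.
Applied to $E^\vee$, it then lowers $b$ to $1$.
We obtain $g \in \Tw_\Gamma$ such that $gE$ is locally a complex of free modules in degrees $-1$ and $0$.
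Its differential is generically an isomorphism, hence injective.
Therefore $gE$ is a sheaf.
\end{proof}

\end{document}
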